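\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nov}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\bt}[1]{\beta^{(2)}_{#1}}

\title[The Singer Conjecture in dimension four]
{The Singer Conjecture for 4-manifolds with hyperbolic or RFRS fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Singer Conjecture predicts that the $L^2$-homology of a closed aspherical manifold is concentrated in the middle dimension. We prove it for $4$-manifolds whose fundamental group is hyperbolic or virtually RFRS, and hence for all closed negatively curved $4$-manifolds. This follows from a theorem about groups: if $G$ is of type $\FP_2$, is hyperbolic or virtually RFRS, and has $H^1(G;\Q G)=H^2(G;\Q G)=0$, then its first $L^2$-Betti number is zero.
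\end{abstract}
\maketitle

\section{Introduction}

Atiyah introduced the $L^2$-Betti numbers $\bt{i}$ in 1976, and showed that their alternating sum is the Euler characteristic \cite{Atiyah}. Soon afterwards, Singer and Dodziuk \cite{Singer, Dodziuk} proposed using them to attack Hopf's problem on the sign of the Euler characteristic of a negatively curved manifold. For closed manifolds their proposal reads as follows.

\begin{conjecture}[Dodziuk--Singer Conjecture]
\label{conj:DS}
Let $M$ be a closed Riemannian $n$-manifold of negative sectional curvature. Then $\bt{i}(\pi_1M)$ is zero if $i\neq n/2$, and is positive if $i=n/2$.
\end{conjecture}

The vanishing statement is now expected to hold without any assumption on curvature; see \cite[Chapter 11]{Lueck} for a survey.

\begin{conjecture}[Singer Conjecture]
\label{conj:S}
Let $M$ be a closed aspherical $n$-manifold. Then $\bt{i}(\pi_1M)=0$ for all $i\neq n/2$.
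\end{conjecture}

Both conjectures hold in dimension three, by Lott--L\"uck \cite{LottLueck} and geometrisation, so the first open dimension is four. There, Conjecture~\ref{conj:DS} is known for K\"ahler manifolds \cite{Gromov}, and under additional quantitative bounds on the curvature \cite{DonnellyXavier, JostXin, DiCerboStern}. Arguments that use only the curvature of the universal cover cannot do without such bounds, because of examples of Anderson \cite{Anderson}. Conjecture~\ref{conj:S} in dimension four was proved by Davis--Okun \cite{DavisOkun} for manifolds arising from right-angled Coxeter groups, and by Okun--Schreve \cite{OkunSchreve} for manifolds admitting a suitable hierarchy of hypersurfaces. Avramidi--Okun--Schreve \cite{AOS} have treated certain Gromov--Thurston branched covers.

We settle Conjecture~\ref{conj:DS} in dimension four, and we obtain Conjecture~\ref{conj:S} in that dimension for two large classes of fundamental groups. One is the class of (Gromov) hyperbolic groups. The other consists of the groups that are virtually \emph{residually finite rationally solvable} (RFRS) in the sense of Agol \cite{Agol}, and it contains all virtually special groups.

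\begin{theorem}
\label{thm:main}
Conjecture~\ref{conj:DS} holds for $n=4$. Conjecture~\ref{conj:S} holds for $n=4$ whenever $\pi_1M$ is hyperbolic or virtually RFRS.
\end{theorem}

We do not prove Conjecture~\ref{conj:S} for arbitrary aspherical $4$-manifolds; see Question~\ref{q:general}.

By Poincar\'e duality, the content of Theorem~\ref{thm:main} is that $\bt{1}$ vanishes. For this we need only the following consequence of being a manifold group.

\begin{dfn}
A group $G$ is \emph{$1$-acyclic at infinity} if it is of type $\FP_2$ and $H^1(G;\Q G)=H^2(G;\Q G)=0$.
\end{dfn}

This property passes to finite-index subgroups, and it holds for all Poincar\'e duality groups of dimension at least three.

\begin{theorem}
\label{thm:general}
Let $G$ be $1$-acyclic at infinity. If $G$ is virtually RFRS or hyperbolic, then $\bt{1}(G)=0$.
\end{theorem}

Free groups and surface groups show that neither of the two cohomological conditions can be dropped. In dimension three, Theorem~\ref{thm:general} implies that every virtually RFRS Poincar\'e duality group is virtually a $3$-manifold group, see Corollary~\ref{cor:Wall}.

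Our argument for RFRS groups resembles one in the work of Gardam--Kielak--Logan on the Surface Group Conjectures \cite[Section 2.1]{GKL}. Given an epimorphism $G\to\Z$ with kernel $K$, they compute $\bt{1}(G)$ using twisted Laurent polynomials over the Linnell skew-field of $K$, and compare the outcome with a decomposition of $K$ as a free product. In their setting the Betti number is known to vanish, and this limits the number of free factors. In ours the vanishing is the conclusion. Finitely generated subgroups of $K$ have Grushko decompositions, and $1$-acyclicity at infinity forces the contributions of the free factors to cancel. This makes the first Novikov cohomology of $G$ vanish (Proposition~\ref{prop:Novikov}), which for RFRS groups is enough, thanks to a theorem of Kielak.

A hyperbolic group is not known to have a virtual epimorphism to $\Z$, so the tree-like structure has to be found elsewhere. We show that if $\bt{1}(G)>0$, then functions of finite energy map $\partial G$ onto a non-trivial continuum of dimension one. When $G$ is $1$-acyclic at infinity this leads to an action on a dendrite, which is ruled out by the methods that Bowditch, Levitt and Swarup developed for the cut point conjecture \cite{Bowditch99, Levitt, Swarup}. Quotients of $\partial G$ defined by continuous $\ell^p$-cohomology classes were studied earlier by Bourdon--Kleiner \cite{BourdonKleiner}.

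We use the basic properties of $L^2$-Betti numbers freely \cite{Lueck}. In particular, they are multiplied by the index on passing to a finite-index subgroup, as is the von Neumann rank of a matrix over $\Q G$. An RFRS group $G$ is torsion free and satisfies the Atiyah conjecture, so von Neumann ranks are ranks over the Linnell skew-field $\D(G)\supseteq\Q G$; see \cite{Kielak}. Manifolds are assumed to be connected.

\section{Groups that are 1-acyclic at infinity}

The two halves of Theorem~\ref{thm:general} are proved in the first two subsections, which can be read independently. Theorem~\ref{thm:main} is deduced in the third.

\subsection{RFRS groups}

Let $\psi\colon G\to\Z$ be an epimorphism with kernel $K$, and pick $t\in G$ with $\psi(t)=1$. The \emph{Novikov ring} $\Nov=\Nov(G,\psi)$ is the ring of twisted Laurent series
\[
\sum_{j\geqslant j_0}x_jt^j,\qquad j_0\in\Z,\quad x_j\in\Q K.
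\]
It contains $\Q G$, and is thereby a left $\Q G$-module. For $L\leqslant G$, right multiplication makes $H^1(L;\Q G)$ into a right $\Q G$-module, and gives a map
\begin{equation}
\label{eq:compare}
H^1(L;\Q G)\otimes_{\Q G}\Nov\longrightarrow H^1(L;\Nov).
\end{equation}

\begin{lemma}
\label{lem:Grushko}
If $G$ is torsion free and $L$ is a finitely generated subgroup of $K$, then \eqref{eq:compare} is an isomorphism.
\end{lemma}

\begin{proof}
By the theorems of Grushko and Stallings \cite{Stallings}, we have
\[
L=L_1*\dots*L_r*F(x_1,\dots,x_s),
\]
where every $L_i$ is finitely generated and one-ended, and the last factor is free. Let $V$ stand for either $\Q G$ or $\Nov$.

As $L_i\leqslant K$, each $\Q Kt^j$ is a free $\Q L_i$-module. As $L_i$ is finitely generated and one-ended, its cohomology with free coefficients vanishes in degrees $0$ and $1$. A cocycle $L_i\to\Nov$ takes values in $\prod_{j\geqslant j_0}\Q Kt^j$ for some $j_0$, again by finite generation, and cohomology commutes with products. Hence $H^0(L_i;V)=H^1(L_i;V)=0$ for both choices of $V$. In other words, every cocycle $L_i\to V$ is of the form $x\mapsto(x-1)v$ for a unique $v\in V$.

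A cocycle on a free product is the same thing as a cocycle on each factor. We conclude that $H^1(L;V)$ is the cokernel of
\[
V\to V^{r+s},\qquad v\mapsto\big(v,\dots,v,(x_1-1)v,\dots,(x_s-1)v\big).
\]
This description is compatible with left module maps $\Q G\to V$, and so the lemma follows from right exactness of the tensor product.
\end{proof}

\begin{proposition}
\label{prop:Novikov}
Let $G$ be torsion free and $1$-acyclic at infinity. Then $H^1(G;\Nov(G,\psi))=0$ for every epimorphism $\psi\colon G\to\Z$.
\end{proposition}

\begin{proof}
Since $G$ is of type $\FP_2$, a theorem of Bieri--Strebel \cite[Theorem A]{BieriStrebel} expresses it as an HNN extension whose vertex group $B$ and edge group $C$ are finitely generated subgroups of $K$. For every $\Q G$-module $V$ there is a Mayer--Vietoris sequence
\[
H^0(C;V)\to H^1(G;V)\to H^1(B;V)\xrightarrow{\theta_V}H^1(C;V)\to H^2(G;V),
\]
natural in $V$. Our assumption says that $\theta_{\Q G}$ is an isomorphism of right $\Q G$-modules. By naturality and Lemma~\ref{lem:Grushko}, the map $\theta_{\Nov}$ is identified with $\theta_{\Q G}\otimes\mathrm{id}_{\Nov}$, so it is an isomorphism too.

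The group $C$ is non-trivial, since otherwise $G=B*\Z$ would have more than one end. Thus $C$ is an infinite subgroup of $K$, and $H^0(C;\Nov)=0$. The sequence now gives $H^1(G;\Nov)=0$.
\end{proof}

To pass from Novikov rings to $L^2$-Betti numbers we use the following special case of a theorem of Kielak.

\begin{theorem}[{\cite[Theorem 5.2]{Kielak}}]
\label{thm:Kielak}
Let $G$ be a non-trivial finitely generated RFRS group, and let $C_\bullet$ be a finite complex of finitely generated free $\Q G$-modules such that $\D(G)\otimes_{\Q G}C_\bullet$ is acyclic. Then there are a finite-index subgroup $H\leqslant G$ and an epimorphism $\psi\colon H\to\Z$ such that $\Nov(H,\psi)\otimes_{\Q H}C_\bullet$ is acyclic.
\end{theorem}

We will apply it to a maximal invertible submatrix of a differential. (For recent work on the second $L^2$-Betti number of RFRS groups and its relation to coherence, see Fisher--Linton--S\'anchez-Peralta \cite{FLS}.)

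\begin{theorem}
\label{thm:RFRS}
If $G$ is virtually RFRS and $1$-acyclic at infinity, then $\bt{1}(G)=0$.
\end{theorem}

\begin{proof}
We may assume that $G$ is RFRS and non-trivial. Take an exact sequence of left modules
\[
\Q G^r\xrightarrow{\ J\ }\Q G^d\longrightarrow\Q G\longrightarrow\Q\longrightarrow0,
\]
where the matrix $J$ acts on row vectors. Let $q$ be the rank of $J$ over $\D(G)$, and let $A$ be a $q\times q$ submatrix of $J$ that is invertible over $\D(G)$. Apply Theorem~\ref{thm:Kielak} to the two-term complex defined by $A$. We obtain a subgroup $H$, of index $m$ say, and an epimorphism $\psi\colon H\to\Z$. Write $K=\ker\psi$ and $\Nov=\Nov(H,\psi)$.

Restricting scalars to $\Q H$ turns $J$ into an $mr\times md$ matrix. After reordering rows and columns, it has the form
\[
J'=\begin{pmatrix}A'&P\\ *&*\end{pmatrix},
\]
where $A'$ is the $mq\times mq$ matrix coming from $A$. By the choice of $H$ and $\psi$, the matrix $A'$ is invertible over $\Nov$. The rank of $J'$ over $\D(H)$ is $mq$.

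As in \cite[Section 2.1]{GKL}, the skew-field $\D(H)$ is the Ore localisation of the twisted Laurent polynomial ring $\D(K)[t,t^{-1}]$. It therefore embeds in the skew-field $\mathbb L=\D(K)((t))$ of twisted Laurent series. The ring $\Nov$ also embeds in $\mathbb L$, and the two embeddings agree on $\Q H$. Over $\mathbb L$ the matrix $J'$ still has rank $mq$, so each of its rows is a left linear combination of the first $mq$ rows. Hence the right $\mathbb L$-vector space of $1$-cocycles
\[
\{c\in\mathbb L^{md}: J'c=0\}
\]
is spanned by the columns of
\[
\begin{pmatrix}-A'^{-1}P\\ I\end{pmatrix}.
\]
These columns have entries in $\Nov$, so they are cocycles with coefficients in $\Nov$. By Proposition~\ref{prop:Novikov}, applied to $H$, they are coboundaries. Thus $H^1(H;\mathbb L)=0$. The dimension of this space is $\bt{1}(H)=m\bt{1}(G)$.
\end{proof}

\subsection{Hyperbolic groups}

Throughout this subsection $G$ is an infinite hyperbolic group. We fix a Cayley graph with respect to a finite generating set, and write $d$ for its metric, $|g|=d(1,g)$, and
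\[
(g|h)=\tfrac12\big(|g|+|h|-d(g,h)\big).
\]
Let $\delta$ be such that $(g|h)\geqslant\min\{(g|z),(z|h)\}-\delta$ for all $g,h,z\in G$. The usual construction of visual metrics \cite[Chapter 7]{GhysHarpe} gives $a\in(0,1)$ and a metric $\rho$ on $G$ with
\begin{equation}
\label{eq:visual}
\tfrac12a^{(g|h)}\leqslant\rho(g,h)\leqslant a^{(g|h)}\qquad\text{for }g\neq h.
\end{equation}
The completion of $(G,\rho)$ is the Gromov compactification $G\cup\partial G$.

The \emph{energy} $E(f)$ of a function $f\colon G\to\R$ is the sum of $|f(x)-f(y)|^2$ over all edges $\{x,y\}$. The functions of finite energy, modulo constants, form a Hilbert space $\mathcal E$ with norm $E^{1/2}$. Let $\mathcal E_0$ be the closure of the subspace of finitely supported functions. The quotient $\mathcal E/\mathcal E_0$ is the first reduced $L^2$-cohomology of $G$, so
\begin{equation}
\label{eq:criterion}
\bt{1}(G)=0\quad\Longleftrightarrow\quad\mathcal E=\mathcal E_0.
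\end{equation}

For an oriented edge $e=(x,y)$, the \emph{dipole} $u_e$ is the unique function of finite energy such that $u_e(y)=0$ and
\[
\langle u_e,f\rangle=f(x)-f(y)\qquad\text{for all }f\in\mathcal E.
\]
A function orthogonal to all dipoles is constant, so the dipoles span a dense subspace of $\mathcal E$. They are permuted by $G$, since $u_{ge}(gz)=u_e(z)$. They also obey a maximum principle on arbitrary, possibly infinite, sets. For $S\subseteq G$, let $\operatorname{Fr}S$ denote the set of vertices outside $S$ that have a neighbour in $S$.

\begin{lemma}
\label{lem:max}
Let $u$ be the dipole of the edge $(x,y)$, let $S\subseteq G\smallsetminus\{x,y\}$, and let $I$ be a closed interval. If $u(\operatorname{Fr}S)\subseteq I$, then $u(S)\subseteq I$.
\end{lemma}

\begin{proof}
Let $\tau\colon\R\to I$ be the nearest point retraction. Define $f$ to be $\tau\circ u$ on $S$ and $u$ elsewhere. Then $f=\tau\circ u$ on $S\cup\operatorname{Fr}S$, so $f$ varies by no more than $u$ does along each edge, and $E(f)\leqslant E(u)$. Also $\langle u,f\rangle=u(x)-u(y)=E(u)$. Hence $E(f-u)=E(f)-E(u)\leqslant0$. So $f-u$ is constant, and it vanishes at $x$.
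\end{proof}

For a function $u$ and a vertex $z$, put
\[
\omega_u(z)=\sup\big\{|u(g)-u(z)|: g\in G,\ \rho(z,g)\leqslant2a^{|z|}\big\}.
\]
The next result is modelled on the Courant--Lebesgue lemma: we find a sphere on which $u$ varies little, and then apply the maximum principle to the ball that it bounds.

\begin{proposition}
\label{prop:osc}
If $u$ is a dipole, then $\sum_{|z|=n}\omega_u(z)^2\to0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
All constants below depend only on the Cayley graph and on $a$. Let $\nabla(h)$ be the maximum of $|u(h)-u(h')|$ over the neighbours $h'$ of $h$, so that $\sum_h\nabla(h)^2\leqslant2E(u)$. For $|z|=n$ and $k\geqslant0$, let
\[
N_k(z)=\{h\in G:(h|z)\geqslant n-k\}.
\]
We record three facts about these sets.
\begin{enumerate}
\item If $h\in N_k(z)$, then $|h|\geqslant n-k$. If $d(z,h)\leqslant k$, then $h\in N_k(z)$.
\item By \eqref{eq:visual}, for every $c$ there is a $k$ such that $\rho(z,h)\leqslant ca^n$ implies $h\in N_k(z)$.
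\item If $|z|=|z'|=n$ and $N_k(z)$ meets $N_k(z')$, then $(z|z')\geqslant n-k-\delta$, and so $d(z,z')\leqslant2k+2\delta$. Hence the number of sets $N_k(z)$ with $|z|=n$ that contain a given vertex is bounded in terms of $k$.
\end{enumerate}

Fix $z$ with $|z|=n$. For $r\in[2a^n,3a^n]$ let $S_r=\{g\in G:\rho(z,g)\leqslant r\}$. By (2), and because $(\,\cdot\,|z)$ changes by at most $1$ along an edge, there is an integer constant $l$ with $S_r\cup\operatorname{Fr}S_r\subseteq N_l(z)$. We take $n$ so large that both ends of the edge defining $u$ have length less than $n-l$. Then Lemma~\ref{lem:max} applies to $S_r$.

For $m\geqslant n-l$ define
\[
A_m(r)=\big\{h\in G:|h|=m,\ |\rho(z,h)-r|\leqslant2a^{m-1}\big\}.
\]
By (2) there is a constant $k\geqslant l+2\delta$ such that all of these sets lie in $N_k(z)$. Put
\[
\Theta(z)=\sum_{h\in N_k(z)}\nabla(h)^2,\qquad
\mu_m(r)=\Big(\sum_{h\in A_m(r)}\nabla(h)^2\Big)^{1/2}.
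\]

Let $g\in\operatorname{Fr}S_r$. Every neighbour of $g$ is within $\rho$-distance $a^{|g|-1}$ of it, so $r<\rho(z,g)\leqslant r+a^{|g|-1}$. Choose a geodesic $1=g_0,g_1,\dots,g_{|g|}=g$. We have $\rho(g_m,g)\leqslant a^m$, and therefore
\[
g_m\in A_m(r)\qquad\text{for }n-l\leqslant m\leqslant|g|.
\]
Moreover $(g_{n-l}|g)=n-l$ and $(g|z)\geqslant n-l$. Thus $(g_{n-l}|z)\geqslant n-l-\delta$, which gives $d(z,g_{n-l})\leqslant l+2\delta\leqslant k$. We travel from $z$ to $g_{n-l}$ along a geodesic, which stays in $N_k(z)$ by (1), and then on to $g$ through the vertices $g_m$. This yields
\begin{equation}
\label{eq:frontier}
|u(g)-u(z)|\leqslant k\,\Theta(z)^{1/2}+\sum_{m\geqslant n-l}\mu_m(r).
\end{equation}
The right-hand side does not depend on $g\in\operatorname{Fr}S_r$. By Lemma~\ref{lem:max}, the same bound holds for all $g\in S_r$. So it is an upper bound for $\omega_u(z)$, whichever $r$ we take.

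We now average over $r\in[2a^n,3a^n]$. A given vertex lies in $A_m(r)$ only for $r$ in an interval of length at most $4a^{m-1}$. So the average of $\mu_m^2$ is at most $4a^{m-1-n}\Theta(z)$. By the Cauchy--Schwarz inequality, the average of the sum in \eqref{eq:frontier} is at most
\[
2\,\Theta(z)^{1/2}\sum_{m\geqslant n-l}a^{(m-1-n)/2}.
\]
This geometric series converges and does not depend on $n$. Hence $\omega_u(z)^2\leqslant C\,\Theta(z)$ for a constant $C$. Finally, (1) and (3) give a constant $C'$ with
\[
\sum_{|z|=n}\omega_u(z)^2\leqslant C'\sum_{|h|\geqslant n-k}\nabla(h)^2,
\]
and the last sum is the tail of a convergent series.
\end{proof}

\begin{corollary}
\label{cor:area}
Every dipole extends continuously to $G\cup\partial G$. For any two dipoles $u$ and $v$, the image of $(u,v)\colon\partial G\to\R^2$ has Lebesgue measure zero.
\end{corollary}

\begin{proof}
Every $g\in G$ with $|g|\geqslant n$ is within $\rho$-distance $a^n$ of a vertex of length $n$. Hence $\partial G$ is covered by the open balls $B_z\subseteq G\cup\partial G$ of radius $2a^n$ centred at the vertices $z$ with $|z|=n$. On $B_z\cap G$ the function $u$ stays within $\omega_u(z)$ of $u(z)$, and $\max_{|z|=n}\omega_u(z)\to0$. So $u$ extends continuously, and the extension satisfies the same bound on $B_z$.

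It follows that the image of $(u,v)$ is covered by rectangles of total area at most $4\sum_{|z|=n}\omega_u(z)\omega_v(z)$. This tends to zero by Proposition~\ref{prop:osc} and the Cauchy--Schwarz inequality.
\end{proof}

Consider the continuous map
\[
\Phi=(u_e)_e\colon\partial G\longrightarrow\prod_e\R,
\]
where $e$ runs over the countable set of oriented edges. Let $\pi\colon\partial G\to T$ be the quotient map that collapses each connected component of each fibre of $\Phi$ to a point. By the monotone-light factorisation theorem \cite[Chapter VIII]{Whyburn}, the space $T$ is compact and metrisable, and the induced map $T\to\Phi(\partial G)$ has totally disconnected fibres. Since $G$ permutes the dipoles, it acts on $T$ by homeomorphisms, and $\pi$ is equivariant.

\begin{proposition}
\label{prop:curve}
The space $T$ has topological dimension at most one. If $\Phi$ is constant, then $\bt{1}(G)=0$.
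\end{proposition}

\begin{proof}
Let $Y=\Phi(\partial G)$. For each $e$, let $D_e\subset\R$ be the set of terms of a sequence of standard Gaussian random variables, with all of the variables independent. Almost surely every $D_e$ is dense. By Corollary~\ref{cor:area}, almost surely there is no point $y\in Y$ with $y_e\in D_e$ and $y_{e'}\in D_{e'}$ for two distinct indices $e$ and $e'$. We fix sets with these two properties.

For $s\in D_e$, the compact set $\{y\in Y:y_e=s\}$ is contained in $\{s\}\times\prod_{e'\neq e}(\R\smallsetminus D_{e'})$. So it is totally disconnected, and has dimension at most zero. Now $Y$ has a basis of open sets, each defined by finitely many inequalities $s<y_e<s'$ with $s,s'\in D_e$. The frontier of such an open set lies in a finite union of the compact sets above, and so has dimension at most zero. Therefore $\dim Y\leqslant1$. The fibres of $T\to Y$ have dimension zero, so $\dim T\leqslant1$ by \cite[Theorem VI.7]{HurewiczWallman}.

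Suppose that $\Phi$ is constant, and let $u$ be a dipole. After subtracting a constant, $u$ vanishes on $\partial G$, and so $u(g)\to0$ as $|g|\to\infty$. Let $\tau_\varepsilon$ be the nearest point retraction of $\R$ onto $[-\varepsilon,\varepsilon]$. Then $u-\tau_\varepsilon\circ u$ has finite support, and $E(\tau_\varepsilon\circ u)\to0$ as $\varepsilon\to0$ by dominated convergence. Thus every dipole lies in $\mathcal E_0$. Hence $\mathcal E=\mathcal E_0$, and \eqref{eq:criterion} applies.
\end{proof}

Recall that a \emph{dendrite} is a compact, connected, locally connected metrisable space that contains no embedded circle. Two points $x,y$ of a dendrite are joined by a unique arc $[x,y]$, and the topology is induced by an $\R$-tree metric \cite{MayerOversteegen}. An action by homeomorphisms on an $\R$-tree is \emph{non-nesting} if no group element maps a compact arc to a proper subset of itself. We will use the following theorems of Levitt and of Rips and Bestvina--Feighn.

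\begin{theorem}
\label{thm:trees}
Let $\Gamma$ be a finitely presented group.
\begin{enumerate}
\item \textup{\cite[Theorem 1]{Levitt}} If $\Gamma$ has a non-nesting action on an $\R$-tree with no global fixed point, then it has an isometric action on some $\R$-tree with no global fixed point. A subgroup that fixes an arc in the second tree fixes an arc in the first.
\item \textup{\cite[Theorem 9.5]{BestvinaFeighn}} If $\Gamma$ has a minimal, stable, isometric action on an $\R$-tree that is neither a point nor a line, then $\Gamma$ splits over an $F$-by-cyclic subgroup, where $F$ fixes an arc.
\end{enumerate}
\end{theorem}

An action is stable, in particular, if its arc stabilisers are finite of bounded order. The next statement is essentially due to Bowditch \cite{Bowditch99} and Levitt \cite{Levitt}; we include the deduction in the form that we need.

\begin{proposition}
\label{prop:dendrite}
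If $G$ is one-ended and $T$ is a dendrite with more than one point, then $G$ splits over a two-ended subgroup.
\end{proposition}

\begin{proof}
Let $T^\circ$ be the set of cut points of $T$. It is $G$-invariant and contains the interior of every arc, so it is a non-empty $\R$-tree. All orbits in $\partial G$, and hence in $T$, are dense. So $G$ fixes no point of $T^\circ$.

Let $g\in G$ have infinite order, and let $p^+,p^-\in T$ be the images of its attracting and repelling points in $\partial G$. As $n\to\infty$, we have $g^ny\to p^+$ for every $y\neq p^-$, and $g^{-n}y\to p^-$ for every $y\neq p^+$. In particular, $g$ fixes at most two points of $T$. A subgroup fixing an arc is therefore a torsion subgroup of a hyperbolic group, and such subgroups are finite of bounded order.

We claim that the action on $T^\circ$ is non-nesting. Suppose that $gJ\subsetneq J$ for a compact arc $J\subseteq T^\circ$. Then $g$ has infinite order, and after replacing it by $g^2$ we may assume that it preserves the orientation of $J$. Some endpoint $x$ of $J$ is moved by $g$, so $x\neq p^\pm$. The sequence $g^nx$ is monotone in $J$ and converges to $p^+$. Hence $p^+$ lies in $J$, so it is a cut point, and $g^nx\in[p^+,x]$ for all $n\geqslant0$.

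Thus $x\in[p^+,g^{-n}x]$, which means that the points $g^{-n}x$ avoid the component of $T\smallsetminus\{x\}$ containing $p^+$. This component is open and $g^{-n}x\to p^-$, so $p^-\neq p^+$. Let $U$ be the component of $T\smallsetminus\{p^+\}$ containing $p^-$. It is open and $g$-invariant. As $p^+$ is a cut point, there exists $y\notin U\cup\{p^+\}$. The points $g^{-n}y$ lie outside $U$, and yet converge to $p^-\in U$. This contradiction proves the claim.

By Theorem~\ref{thm:trees}(1), the group $G$ acts isometrically on an $\R$-tree, with no global fixed point and with finite arc stabilisers of bounded order. We pass to the minimal subtree. It is not a line, since then $G$ would be finite-by-solvable, whereas it contains a non-abelian free group. By Theorem~\ref{thm:trees}(2), the group $G$ splits over a finite-by-cyclic subgroup. This subgroup is infinite because $G$ is one-ended.
\end{proof}

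\begin{theorem}
\label{thm:hyperbolic}
If $G$ is hyperbolic and $1$-acyclic at infinity, then $\bt{1}(G)=0$.
\end{theorem}

\begin{proof}
The statement is trivial for finite groups, so we may assume that $G$ is infinite, and hence one-ended. Then $\partial G$ is connected, locally connected, and has no cut point \cite{BestvinaMess, Bowditch99, Swarup}. By Bestvina--Mess \cite{BestvinaMess}, the \v{C}ech cohomology group $\check H^1(\partial G;\Z)$ is isomorphic to $H^2(G;\Z G)$, so its tensor product with $\Q$ is zero. First integral \v{C}ech cohomology is always torsion free, and therefore
\[
\check H^1(\partial G;\Z)=0.
\]

We first show that $G$ does not split over a two-ended subgroup. If it did, then $\partial G$ would have a local cut point \cite[Theorem 6.2]{Bowditch98}, that is, a point $\xi$ such that $\partial G\smallsetminus\{\xi\}$ has more than one end. (This includes the Fuchsian case, where $\partial G$ is a circle.) Since $\partial G\smallsetminus\{\xi\}$ is connected, its first compactly supported \v{C}ech cohomology group would be non-zero. But that group is $\check H^1(\partial G;\Z)$.

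Next we show that $T$ is a dendrite. Being a quotient of $\partial G$, it is connected and locally connected. Suppose that it contains a circle $S^1$. By Proposition~\ref{prop:curve} we have $\dim T\leqslant1$, so the identity of $S^1$ extends to a map $f\colon T\to S^1$ by \cite[Theorem VI.4]{HurewiczWallman}. As $\check H^1(\partial G;\Z)=0$, the map $f\circ\pi$ lifts to the universal cover $\R$ of $S^1$. The fibres of $\pi$ are connected, so the lift is constant on each of them, and it descends to a lift of $f$. Restricting to $S^1$, we have lifted the identity of the circle to $\R$, which is absurd.

By Proposition~\ref{prop:dendrite}, the dendrite $T$ is a single point. So $\Phi$ is constant, and Proposition~\ref{prop:curve} completes the proof.
\end{proof}

Theorems~\ref{thm:RFRS} and~\ref{thm:hyperbolic} together give Theorem~\ref{thm:general}.

\subsection{Manifolds}

\begin{corollary}
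\label{cor:manifolds}
Let $M$ be a closed aspherical $n$-manifold with $n\geqslant3$. If $G=\pi_1M$ is hyperbolic or virtually RFRS, then $\bt{i}(G)=0$ for $i\in\{0,1,n-1,n\}$.
\end{corollary}

\begin{proof}
The group $G$ is a Poincar\'e duality group of dimension $n$, so it is of type $\FP$ and $H^i(G;\Q G)=0$ for $i\neq n$. Thus $\bt{1}(G)=0$ by Theorem~\ref{thm:general}, and $\bt{0}(G)=0$ because $G$ is infinite. Poincar\'e duality, applied in the orientation cover, gives $\bt{i}(G)=\bt{n-i}(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement about Conjecture~\ref{conj:S} is the case $n=4$ of Corollary~\ref{cor:manifolds}. A closed negatively curved $4$-manifold $M$ is aspherical and has hyperbolic fundamental group. So its $L^2$-Betti numbers vanish outside degree two, and $\bt{2}(\pi_1M)=\chi(M)$. This number is positive by a theorem of Milnor, recorded by Chern \cite{Chern}.
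\end{proof}

\section{Connections}

We finish with consequences of Theorem~\ref{thm:general} for some other well-known problems.

\subsection{Euler characteristic and signature}

It is conjectured that every closed oriented aspherical $4$-manifold satisfies $\chi(M)\geqslant|\sigma(M)|$, where $\sigma$ is the signature; see \cite[Chapter 11]{Lueck}. This strengthens the Hopf--Thurston inequality $\chi(M)\geqslant0$.

\begin{corollary}
Let $M$ be a closed oriented smooth aspherical $4$-manifold whose fundamental group is hyperbolic or virtually RFRS. Then $\chi(M)\geqslant|\sigma(M)|$.
\end{corollary}

\begin{proof}
By Atiyah's $L^2$-index theorem \cite{Atiyah}, the signature equals the $L^2$-signature, whose absolute value is at most $\bt{2}(\pi_1M)$. By Theorem~\ref{thm:main}, the latter is $\chi(M)$.
\end{proof}

The two halves of Theorem~\ref{thm:general} rely on very different features of the group, which suggests that neither feature is essential. A positive answer to the following would give Conjecture~\ref{conj:S} in dimension four in full.

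\begin{question}
\label{q:general}
Is $\bt{1}(G)=0$ for every finitely presented group $G$ that is $1$-acyclic at infinity?
\end{question}

\subsection{Poincar\'e duality groups of dimension three}

Wall's Conjecture in dimension three asserts that every $3$-dimensional Poincar\'e duality group is the fundamental group of a closed aspherical $3$-manifold. It holds for cubulated hyperbolic groups, by work of Markovic \cite{Markovic} and Ha\"issinsky \cite{Haissinsky}. For RFRS Poincar\'e duality groups, the available fibring theorems \cite{Kielak, FIK} take the vanishing of $L^2$-Betti numbers as a hypothesis. In degree one we can now remove it.

\begin{corollary}
\label{cor:Wall}
Let $G$ be an infinite virtually RFRS group that is $1$-acyclic at infinity. Then a finite-index subgroup of $G$ maps onto $\Z$ with finitely generated kernel. If $G$ is a Poincar\'e duality group of dimension three, then this subgroup is the fundamental group of a closed surface bundle over the circle.
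\end{corollary}

\begin{proof}
By the main theorem of \cite{Kielak}, an infinite finitely generated virtually RFRS group has a finite-index subgroup of the required kind if and only if its first $L^2$-Betti number is zero. So the first assertion follows from Theorem~\ref{thm:RFRS}.

A finitely generated kernel of an epimorphism from a $3$-dimensional Poincar\'e duality group to $\Z$ is a $2$-dimensional Poincar\'e duality group \cite{HillmanKochloukova}, and hence a surface group \cite{EckmannMueller, EckmannLinnell}. By the Dehn--Nielsen theorem, the action of a generator of $\Z$ on this kernel is induced by a homeomorphism of the surface. Its mapping torus is the required bundle.
\end{proof}

Finally, a torsion-free hyperbolic group with boundary $S^2$ is a Poincar\'e duality group of dimension three \cite{BestvinaMess}. By Theorem~\ref{thm:hyperbolic} and duality, all of its $L^2$-Betti numbers vanish. This is what Cannon's Conjecture predicts, and the proof above does not use that conjecture.

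\end{document}
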